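# Closed hyperbolic 4-manifolds contain filling, nearly geodesic hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed hyperbolic $n$-manifold with $n\ge4$. We prove that $M$ contains closed immersed $3$-manifolds with arbitrarily small second fundamental form that are not homotopic to totally geodesic ones. When $n=4$, these hypersurfaces can be taken strongly filling. As a corollary, the fundamental group of every closed hyperbolic $4$-manifold is cubulated and virtually special. This settles a conjecture of Wise and a question of Al Assal and Lowe for closed $4$-manifolds. The main tools are a periodic point theorem for right-angled Coxeter groups and the flexibility of a slightly bent right-angled polyhedron.

## 1. Introduction

Let $M=\Gamma\backslash\mathbb H^n$ be a closed hyperbolic manifold. A closed immersed submanifold is *$\epsilon$-geodesic* if its second fundamental form has norm less than $\epsilon$ everywhere. For $\epsilon<1$ its geodesics are uniform quasigeodesics of $\mathbb H^n$, so it is $\pi_1$-injective with convex cocompact image. Following Rubinstein and Sageev [RS], such a hypersurface is *strongly filling* if any two points of $\partial\mathbb H^n$ are separated by the limit set of one of its lifts.

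Han [Han] proved that nearly geodesic surfaces in a closed hyperbolic $3$-manifold are strongly filling, with finitely many totally geodesic exceptions. Han and Jiang [HJ] extended this to hypersurfaces in all dimensions. For $n=3$ the surfaces exist by Kahn and Marković [KM]. Our main theorem gives existence for $n=4$.

**Theorem 1.1.** *Let $M$ be a closed hyperbolic $4$-manifold and $\epsilon>0$. Then $M$ contains a connected, closed, $\epsilon$-geodesic hypersurface that is strongly filling and is not homotopic to a totally geodesic one.*

**Corollary 1.2.** *Let $M$ be a closed hyperbolic $4$-manifold. Then $\pi_1(M)$ acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex and is virtually special. In particular:*

1. *$\pi_1(M)$ is large and linear over $\mathbb Z$, and its quasiconvex subgroups are separable;*
2. *$M$ has finite covers with arbitrarily large first Betti number;*
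3. *some finite cover of $M$ contains an embedded $\pi_1$-injective closed hypersurface.*

Combining Theorem 1.1 with a theorem of Bogachev [Bog] gives the singularity conjecture of Kaimanovich and Le Prince for cocompact lattices in dimension four.

**Corollary 1.3.** *Let $\Gamma<\mathrm{Isom}(\mathbb H^4)$ be a cocompact lattice. Every random walk on $\Gamma$ whose support is finite and generates $\Gamma$ as a semigroup has hitting measure singular to Lebesgue measure.*

The construction works in any codimension.

**Theorem 1.4.** *Let $M$ be a closed hyperbolic $n$-manifold, $n\geq4$, and let $\epsilon>0$. Then some closed hyperbolic $3$-manifold admits an $\epsilon$-geodesic immersion in $M$ that is not homotopic to a totally geodesic one.*

We do not obtain hypersurfaces when $n\ge5$.

Here is an outline of the proof. Let $W$ be the reflection group of a right-angled polyhedron $P\subset\mathbb H^3$. We assign a frame of $M$ to each vertex of the tiling by copies of $P$, so that nearby frames are placed almost as in the model. A periodic assignment gives the immersion. After the frame bundle is discretized, the problem is to find a periodic point in a subshift over $W$.

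Theorem 3.2 produces one from any class of local probability laws that can be glued and completed. We use truncated, nearly Gaussian laws. To keep them in a bounded set, we need certain faces of $P$ to deform independently. This fails in $\mathbb H^3$, where $P$ is rigid. It holds after $P$ is bent slightly into $\mathbb H^4$, and this is where we use $n\geq4$.

### 1.1. Motivation from filling hypersurfaces and cubulations

Wise [Wi, Conjecture 13.52] conjectured that cocompact real hyperbolic lattices are cubulated. In dimension three this follows from [KM] and Bergeron–Wise [BW]. Earlier results in higher dimensions concern special families, such as arithmetic manifolds of simplest type [BHW]. As noted in [Bog], even one quasiconvex codimension-one subgroup was not known to exist in general.

Al Assal and Lowe [AL, Question 2] asked whether hyperbolic manifolds of dimension at least four contain $\epsilon$-geodesic hypersurfaces not homotopic to totally geodesic ones. The closest earlier work is [HJ], which constructs them in closed arithmetic manifolds of simplest type and shows that their existence implies virtual specialness. Other extensions of [KM], such as [Ham], produce surfaces.

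### 1.2. Motivation from periodic points

The translation of subgroup problems for lattices into periodic point problems is due to Bowen [Bow], who solved them for free groups. Using invariant measures to solve gluing equations along a hierarchy is an idea of Agol [Ag]. Deformations of polyhedral reflection groups into $\mathbb H^4$ were studied by Kapovich [Kap], and our use of stresses comes from classical rigidity theory. The passage from density to strong filling follows [Han].

Section 2 contains preliminaries, and Section 3 proves the periodic point theorem. Section 4 treats the bent polyhedron, and Section 5 constructs the local laws. Section 6 proves the results above.

## 2. Preliminaries

### 2.1. Right-angled Coxeter groups

Let $L$ be a finite flag complex without induced $4$-cycles, with vertex set $S$ and right-angled Coxeter group $W$. Write $W_T$ for the subgroup generated by $T\subset S$. Simplices may be empty. Convexity refers to the Cayley graph, and a *cube* is a coset $gW_\sigma$ with $\sigma$ a simplex. We use three standard facts.

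* **(W1)** Finitely many pairwise intersecting convex sets have a common point. Pairwise crossing walls of a convex set cross in a cube of that set.
* **(W2)** Two disjoint walls cannot both cross two other disjoint walls.
* **(W3)** If $C$ is convex, so is $CW_T$. It is the intersection of the half-spaces containing $C$ whose walls have type outside $T$.

### 2.2. The polyhedron

From Section 4 on, $L$ is the icosahedron with each face subdivided into a large number of equal triangles. It has twelve vertices of degree five, far from one another, and all others have degree six. By Andreev's theorem, $L$ is dual to a compact right-angled polyhedron $P\subset\mathbb H^3$.

Denote its faces by $F_s$, and put $F_\tau=\bigcap_{s\in\tau}F_s$, $F_\emptyset=P$ and $U_T=\bigcup_{s\in T}F_s$. The edge $F_s\cap F_t$ is called $st$. Let $e_s^0\in\mathbb R^{3,1}$ be the unit normals. The normals of any three neighbors of a face are linearly independent, since no three sides of a convex polygon are projectively concurrent.

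Put $G=\mathrm{Isom}(\mathbb H^n)$, $\mathfrak g=\Lambda^2\mathbb R^{n,1}$ and $Y=\Gamma\backslash G$.

### 2.3. Two lemmas on marginals

**Lemma 2.1** (compare [Bow]). *Let $V$ be a finitely generated virtually free group, $\mathcal X$ a finite set and $F\subset V$ finite. Every invariant probability measure on $\mathcal X^V$ has the same marginal on $F$ as some finitely supported invariant probability measure.*

*Proof.* Suppose that $V$ is free and $F$ is a ball. The probabilities of the patterns on $F$ satisfy rational linear equations, which say that the marginals on $F\cap aF$ and $F\cap a^{-1}F$ correspond for each generator $a$. They are therefore a convex combination of nonnegative rational solutions. For such a solution, clear denominators, take that many copies of each pattern, and choose for each generator a permutation matching overlapping patterns. This finite $V$-set realizes the solution.

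In general, apply this to a free subgroup of finite index, with a larger alphabet and a larger $F$, and average over cosets. ∎

**Lemma 2.2.** *Let $\gamma$ be a nondegenerate centered Gaussian density on $\mathbb R^d$, with marginals $\gamma_A$ for $A\subset\{1,\dots,d\}$. There is $C$ with the following property. Let $f_A$ be functions on some of the $\mathbb R^A$, supported in the ball of radius $r\ge1$, with $|f_A|\le\gamma_A$. Suppose that the marginals of $f_A$ and $f_B$ on $A\cap B$ differ by at most $\varepsilon\gamma_{A\cap B}$, where $0\le\varepsilon\le1$. Then there is $f$, supported in the ball of radius $Cr$, with $|f|\le C\gamma$, whose marginal on each $A$ is within $C\varepsilon\gamma_A$ of $f_A$. It depends linearly on the data.*

*Proof.* Close the family under subsets, and correct the marginals in order of increasing $|A|$.

First let $\varepsilon=0$. At stage $A$, the error $h$ has integral zero in each variable. Let $I_i$ denote integration from $-\infty$ in $x_i$. We may instead integrate from whichever end is away from the conditional mean, so the Gaussian tail bound gives $|I_ih|\le C\gamma_A$. The function $I_ih$ still has integral zero in the other variables. Hence all iterated integrals satisfy such a bound.

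Let $b$ be a smooth bump function of mass one on $\mathbb R^{A^c}$, and let $Mx_A$ be the conditional mean of $x_{A^c}$. Consider
$$\Big(\prod_{i\in A}\partial_i\Big)\Big[\Big(\prod_{i\in A}I_i\Big)h(x_A)\cdot b(x_{A^c}-Mx_A)\Big].$$
By the Leibniz rule it is bounded by $C\gamma$. Its marginal is $h$ on $A$ and zero on every $B\not\supset A$. So it corrects $A$ without disturbing earlier stages.

If $\varepsilon>0$, the marginals of $h$ on proper subsets of $A$ are consistent and of relative size $O(\varepsilon)$. Remove them by the case just proved, and continue as before. ∎

## 3. Laws that can be glued and completed have periodic extensions

All objects in this section depend on an index ranging over a set with a filter, on which some function $\kappa$ tends to infinity. For each index, $\mathcal X$ is a finite alphabet. A *law on* $C\subset W$ is a family of probability measures on $\mathcal X^C$, defined eventually. Laws on finite sets are identified if they eventually agree.

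**Definition 3.1.** A *system* specifies, for each finite convex $C\subset W$, a set of *admissible* laws on $C$, subject to the following.

* **(S1)** Translates of admissible laws, and their marginals on convex subsets, are admissible.
* **(S2)** *Gluing.* Let $C_1$, $C_2$ and $C_1\cup C_2$ be convex, with $C_1\cap C_2\neq\emptyset$. If admissible laws on $C_1$ and $C_2$ agree on $C_1\cap C_2$, their conditionally independent product is admissible.
* **(S3)** *Completion.* Let a convex set $C$ be the union of convex sets $C_i$ with a common point. Admissible laws on the $C_i$ that agree on intersections extend to an admissible law on $C$. The extension can be chosen invariant under any finite subgroup preserving the data.

A law on an infinite convex set is admissible if its finite convex marginals are. A *cube family* consists of $W_\sigma$-invariant admissible laws $\nu_\sigma$ on the cubes $W_\sigma$, consistent under inclusion.

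**Theorem 3.2.** *In any system, every cube family extends to a finitely supported, $W$-invariant, admissible law on $W$.*

*Proof.* We use induction on $|S|$, the empty case being trivial. Fix $j\in S$, and put $\Lambda=W_{\mathrm{lk}\,j}$ and $W'=W_{S\setminus j}$. The cosets $g\Lambda$ are called *layers*.

**Step 1: a periodic law along one wall.** The $j$-invariant admissible laws on the sets $C\cup jC$, for $C\subset\Lambda$, form a system on $\Lambda$ with alphabet $\mathcal X^2$. Induction extends the $\nu_{\sigma\cup j}$ to a finitely supported, $\Lambda$-invariant, admissible law $\tilde\lambda$ on $\Lambda\times\langle j\rangle$. Average it with its $j$-translate. Each finite marginal is eventually unchanged. Let $\lambda$ be the marginal on $\Lambda$.

**Step 2: consistent laws on finite sets.** We extend $\nu$ and the marginals of $\lambda$ to a $W'$-invariant consistent family of admissible laws $m_C$, for all finite convex $C\subset W'$.

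Let $\mathcal H(C)$ be the set of walls of $C$ that are disjoint from some other wall of $C$. It is empty exactly when $C$ is a cube. We use induction on its size.

If it is nonempty, the walls crossing all of $\mathcal H(C)$ cross one another by (W2). Any of them that misses $C$ is adjacent to $C$, since a separating wall would be another such wall. Doubling across them gives the largest convex $C^*\supset C$ with $\mathcal H(C^*)=\mathcal H(C)$.

If $C$ lies in a layer, then so does $C^*$ by (W2), and we use $\lambda$. Otherwise consider the maximal half-spaces of $C^*$ bounded by walls of $\mathcal H(C)$. They cover $C^*$. They intersect pairwise, since two disjoint ones would be complementary, whereas one side of each wall in $\mathcal H(C)$ is not maximal. Their laws are already defined. Complete them by (W1) and (S3), invariantly under the finite stabilizer of $C^*$, and translate. A convex subset of $C^*$ either lies in one of these half-spaces or has the same $C^*$. So the family is consistent.

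**Step 3: a new system.** Consider convex sets $Z\subset W'$ that are unions of finitely many layers and a finite set. An *exit* is an endpoint of an edge of $Z$ that is not contained in a layer of $Z$. There are finitely many exits. Indeed, the edges joining two layers are dual to one wall, of a type $t\notin\mathrm{lk}\,j$, and $\mathrm{lk}\,j\cap\mathrm{lk}\,t$ is a simplex. Cutting geodesics at exits shows:

(†) A subset of $Z$ that contains the exits and the points outside the layers of $Z$, and meets each layer of $Z$ in a convex set, is convex.

Call an admissible law on $Z$ *tame* if it has marginal $\lambda$ on each layer of $Z$, and there is a finite set $F$, independent of the index, with the following property. The set $F$ contains the points of $Z$ outside its layers. Given the labels on $F\cap Z$, the layers of $Z$ are independent, and each has the law $\lambda$ conditioned on its own labels in $F$. Any larger $F$ then works too.

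Tame laws satisfy (S1)–(S3) for sets of this kind. For (S1), enlarge $F$. For (S2) and (S3), each layer of the union lies in one of the given sets. This is clear if $\Lambda$ is infinite. If $\Lambda$ is finite, use the vertex of the layer farthest from a common point. Choose a large finite convex $F$, invariant under the given finite group. Glue or complete on $F\cap Z$, and attach the layers conditionally independently. By (†), the marginals on larger finite convex sets arise by repeated use of (S2), so they are admissible.

A labelling of $C\Lambda$ assigns to each $g\in C$ the labelling of $g\Lambda$, read from $g$. By (W3), tame laws on the sets $C\Lambda$ therefore form a system on $W'$ with the finite alphabet $\operatorname{supp}\lambda$.

**Step 4: a cube family for the new system.** Let $\tau$ be a simplex with no vertex equal or adjacent to $j$. Let $\alpha(\tau)$ be the set of vertices of $\mathrm{lk}\,j$ adjacent to all of $\tau$. It is a simplex if $\tau\ne\emptyset$. In that case, let $D_\tau\subset\Lambda$ be the convex hull of all the sets $W_{\alpha(\tau)}W_{\alpha(t)}$, where $t\neq j$ is not adjacent to $j$. The finite set $Q=W_\tau D_\tau$ contains the exits of $W_\tau\Lambda$.

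By induction on $|\tau|$, starting from $\lambda$, we construct a tame law on $W_\tau\Lambda$ that is invariant under $W_{\tau\cup\alpha(\tau)}$, restricts to $m_Q$, and restricts to the earlier laws on $\psi\Lambda$ for all proper faces $\psi$ of the cube $W_\tau$. These data are consistent, since $D_\tau\subset D_{\tau'}$ for $\emptyset\neq\tau'\subset\tau$.

For each proper face $\phi$, in order of dimension and equivariantly, construct a law on $Q\cup\phi\Lambda$ by completing the laws on
$$Q,\qquad Q\cup\phi'\Lambda\quad(\phi'\subsetneq\phi),\qquad (Q\cap\psi\Lambda)\cup\phi\Lambda\quad(\psi\supset\phi\text{ a proper face}).$$
These sets are convex by (†), and all contain $\phi$. Their laws agree on intersections by the previous stages. Finally, complete the laws on all the $Q\cup\phi\Lambda$, which contain $Q$.

For any simplex $\sigma\subset S\setminus j$, put $\tau=\sigma\setminus\mathrm{lk}\,j$. Then $W_\sigma\Lambda=W_\tau\Lambda$ and $\sigma\subset\tau\cup\alpha(\tau)$. So we have a cube family for the new system. Induction gives a finitely supported $W'$-invariant law $m'$ on $W'$ that extends $\nu$ and is tame on every $C\Lambda$.

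**Step 5: amalgamation.** We have $W=W'*_\Lambda(\Lambda\times\langle j\rangle)$. Join copies of $m'$ and $\tilde\lambda$ conditionally independently along the Bass–Serre tree. This gives an invariant law $m_\infty$ extending $\nu$.

For finite convex $C$ and large finite convex $F$, tameness shows that the marginal of $m_\infty$ on $F\cap C\Lambda$ is obtained by gluing finite marginals of $m'$ and $\tilde\lambda$ along a finite tree. Hence $m_\infty$ is admissible.

Choose a normal subgroup $N$ of finite index in $W'$ that fixes $\operatorname{supp}m'$ pointwise, such that $N\cap\Lambda$ fixes $\operatorname{supp}\tilde\lambda$ pointwise. We also require that distinct layers meeting the ball of radius $2\kappa$ remain distinct modulo $N$. This is possible because $\Lambda$ is a retract of the residually finite group $W'$.

Put $\bar\Lambda=\Lambda/(N\cap\Lambda)$, and make the same tree construction on the virtually free group $(W'/N)*_{\bar\Lambda}(\bar\Lambda\times\langle j\rangle)$. Its pullback agrees with $m_\infty$ on the ball of radius $\kappa$, since the relevant subtree maps injectively. Lemma 2.1 replaces it by a finitely supported law with the same marginal on that ball. As $\kappa\to\infty$, this law is admissible and extends $\nu$. ∎

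## 4. A bent polyhedron has independent faces

### 4.1. Sections and stresses

Call $T\subset S$ *small* if it is a simplex, the star of a vertex, or a set $\alpha\cup\{t,t'\}$ with $\alpha$ a simplex and $t,t'\in\mathrm{lk}\,\alpha$ nonadjacent. Sets of the last kind are *pairs*, *paths* or *diamonds*, according as $|\alpha|=0,1,2$. A path is *exceptional* if it consists of three consecutive neighbors of a vertex $w$ of degree five. We then call the other two neighbors $a,b$.

**Lemma 4.1.** *Fix $N$, and let the subdivision be sufficiently fine. Let $T$ be small, and let $X\subset S\setminus T$ be nonempty and connected, with $|X|\le N$. Suppose that each vertex of $X$ has at most two neighbors outside $X\cup T$. Then $T$ is exceptional and $X=\{w\}$.*

*Proof.* Consider a connected full subcomplex of bounded size containing an edge. At each corner of its outer boundary, let $k$ be the number of edges leaving the subcomplex. Combinatorial Gauss–Bonnet gives $\sum(k-2)=6-p\ge5$, where $p\le1$ counts vertices of degree five in the filled-in subcomplex. In the subcomplexes below, vertices of $X$ contribute at most $0$.

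Suppose that at most two vertices of $T$ are adjacent to $X$, and adjoin just these to $X$. Each contributes at most $2$, unless it is a leaf on the outer boundary, when it contributes at most $3$. In that case its neighbor in $X$ has two corners with $k=1$ and contributes $-2$. Different leaves have different neighbors. The total is at most $4$, a contradiction.

So at least three vertices of $T$ are adjacent to $X$, and we use $X\cup T$. If $T$ is a triangle, diamond or star, the sum for $T$ alone is at most $6$, and every boundary vertex of degree six contributes at least $1$. Adjoining $X$ lowers at least two contributions and raises none. Again the total is at most $4$.

If $T$ is a path $t,s,t'$, the contributions are at most $2,1,2$. Equality forces a single vertex $w\in X$ to be adjacent to $T$, and to be adjacent to all three vertices. The first case, with $\{w\}$ in place of $T$, shows that $X=\{w\}$. Hence $w$ has degree five. ∎

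Let $e_s\in\mathbb R^{n,1}$ be unit vectors near the $e_s^0$, with adjacent ones orthogonal. Put $V_{st}=\{e_s,e_t\}^\perp$. A *section off $T$* is a family $\ell_u\in\Lambda^2e_u^\perp$, for $u\notin T$, such that $\ell_u$ and $\ell_{u'}$ have the same projection to $\Lambda^2V_{uu'}$ whenever $u,u'$ are adjacent.

The projections of one element of $\mathfrak g$ form a *constant* section. If $T$ is exceptional, there is also the section with $\ell_w=e_a\wedge e_b$ and all other values zero. Linear combinations of these sections are *standard*.

**Proposition 4.2.** *For a sufficiently fine subdivision, there are such vectors $e_s$, arbitrarily near the $e_s^0$ and spanning a $5$-dimensional space, for which every section off every small set is standard.*

*Proof.* On each triangle avoiding $T$, a section is the projection of a unique element of $\mathfrak g$. For two such triangles sharing the edge $\{s,t\}$ of $L$, these elements differ by $\omega_{st}\,e_s\wedge e_t$. Using the orientation of $L$, we have $\omega_{st}=\omega_{ts}$. Set $\omega=0$ on the other edges, and call $\omega$ the *stress*. A vertex is *interior* if it is neither in $T$ nor adjacent to $T$. At each interior vertex $u$,
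$$\sum_t\omega_{ut}e_t=0.\tag{4.1}$$

The length and orthogonality conditions on the $e_s^0$ are $4|S|-6$ equations in $4|S|$ unknowns. By Weil's theorem that $H^1(W;\mathfrak{so}(3,1))=0$ [We], their differential has a $6$-dimensional kernel. It is therefore onto. This has two consequences.

First, let $e_*$ be a unit vector orthogonal to $\mathbb R^{3,1}$. For every $\xi\in\mathbb R^S$, the implicit function theorem gives solutions
$$e_s(z)=e'_s(z)+z\xi_se_*,\qquad e_s'(z)=e_s^0+O(z^2)\in\mathbb R^{3,1}.$$

Second, at $z=0$ no nonzero system of edge weights satisfies (4.1) at every vertex. So those satisfying it at the interior vertices form a space of dimension at most $N_1$, independent of the subdivision.

Suppose that a section at $z=0$ has a stress whose interior rows have rank at most $N_1$. Since degrees are bounded, the stress has boundedly many nonzero entries. By the isoperimetric inequality in $L$, the section agrees with a constant section outside boundedly many vertices. Subtract this constant.

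If three neighbors $t$ of $u$ have $\ell_t=0$, then $\ell_u\wedge e_t=0$ for three independent vectors, so $\ell_u=0$. Lemma 4.1 thus applies to each component of the support, and the section is standard.

Hence every nonstandard section at $z=0$ has rank greater than $N_1$. By a dimension count, for generic $\xi$ none of their stresses satisfies
$$\sum_t\omega_{ut}\xi_t=0\quad\text{for all interior }u.\tag{4.2}$$
Choose such a $\xi$ for all small $T$ at once, and not a linear function of the $e_s^0$.

Suppose that nonstandard sections existed for nonzero $z_i\to0$. Take them of unit length and orthogonal to the standard ones, in a fixed Euclidean metric. The standard sections vary continuously with constant dimension, so a limit is nonstandard. But the $e_*$-component of (4.1) gives (4.2) for each $z_i$, and hence for the limit. This is a contradiction. ∎

Fix such vectors. Let $r_s\in G$ be the reflection in $e_s$, and let $\rho:W\to G$ be the resulting representation.

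### 4.2. Extending cocycles

On the edge $st$, decompose
$$\mathfrak g=\Lambda^2V_{st}\oplus(e_s\wedge V_{st})\oplus(e_t\wedge V_{st})\oplus\mathbb R\,e_s\wedge e_t$$
into the *even part*, *$s$-part*, *$t$-part* and *mixed part*.

The mixed part is called a *minor coordinate*. If $F_t$ is a pentagon and $a,b$ are its two neighbors opposite $s$, there is one more minor coordinate: the pairing of the $s$-part with $e_a\wedge e_b$. Write $\mathfrak g=\mathfrak g'_{st}\oplus\mathfrak g''_{st}$, where $\mathfrak g'_{st}$ is the kernel of the minor coordinates and the complement is invariant under $r_s$ and $r_t$.

For a subcomplex $U\subset P$, let $B(U)$ be the space of cellular $1$-cocycles with values in the $\mathfrak g'_{st}$. Put
$$E(U)=\bigoplus_{st\subset U}\mathfrak g''_{st},\qquad \mathcal G(U)=B(U)\oplus E(U),\qquad\mathcal G=\mathcal G(P).$$

**Lemma 4.3.**

1. *The minor coordinates of a $\mathfrak g$-valued cocycle on $P$ can be prescribed freely.*
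2. *For small $T$, the restriction $B(P)\to B(U_T)$ is onto. If $T$ is not exceptional, even cocycles have even extensions.*
3. *An element of $B(F_u)$ can be prescribed freely, with values in the $\mathfrak g'_{ut}$, on three consecutive edges.*

*Proof.* The cocycle equation on $F_u$ has two components. The first lies in $e_u\wedge e_u^\perp$ and involves the $u$-parts and mixed parts. The second lies in $\Lambda^2e_u^\perp$.

In each case, a face not prescribed entirely has at least two edges whose $u$-parts are unrestricted. These span $e_u\wedge e_u^\perp$, so the first equations can be solved face by face.

In (1), where $T=\emptyset$, and in (2), we solve the second equations using the even parts on the free edges. The annihilator of the image of this linear system is the space of sections off $T$. Constant sections give no obstruction, since the face boundaries of $P$ sum to zero.

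It remains to treat the section $e_a\wedge e_b$ at $w$. Let $c,d$ be the neighbors of $w$ opposite $a$. The extra minor coordinate of $e_a\wedge v$ on $aw$ is $\langle v,m\rangle$ for a nonzero $m\in\mathrm{span}(e_c,e_d)\cap V_{aw}$. Since $e_b,e_c,e_d$ are independent, there is $v\in V_{aw}$ with $\langle v,m\rangle=0$ and $\langle v,e_b\rangle\ne0$. Adding a multiple of $e_a\wedge v$ on $aw$, balanced on two other free edges of $F_a$, removes the obstruction.

In (3), the even parts on three free edges span $\Lambda^2e_u^\perp$. For a pentagon, the two free edges span the annihilator of $e_a\wedge e_b$, and the same vector $v$ supplies the rest. ∎

Let $K_s\subset\mathcal G$ be the kernel of restriction to $F_s$. Put $K_\alpha=\bigcap_{s\in\alpha}K_s$ and $K_\emptyset=\mathcal G$.

**Proposition 4.4.**

1. *There are an inner product on $\mathcal G$ and commuting orthogonal involutions $J_s$ such that $J_s$ induces $\mathrm{Ad}\,r_s$ on $\mathcal G(F_s)$, fixes $K_s$ pointwise, and preserves $K_t$ for $t$ adjacent to $s$.*
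2. *If $t,t'\in\mathrm{lk}\,\alpha$ are nonadjacent, then $K_{\alpha\cup t}+K_{\alpha\cup t'}=K_\alpha$.*
3. *If $\tau\subset\mathrm{lk}\,\alpha$ is a nonempty simplex, then $\sum_{t\in\tau}K_{\alpha\cup t}=\{x\in K_\alpha:x|_{F_\tau}=0\}$.*

*Proof.* (1) Let $O_s\subset B(F_s)$ consist of the cocycles having only $s$-parts. Extend $o\in O_s$ to each neighboring face $F_t$ by even values on the edges of $F_t$ disjoint from $F_s$, depending linearly on $o(st)$ alone. For a hexagon there are three such edges. For a pentagon there are two, and they suffice because the extra minor coordinate vanishes. Extend further by even values, using Lemma 4.3(2) for the star of $s$.

This gives $B(P)=A\oplus\bigoplus_sO_s$, where $A$ is the space of even cocycles. Let $J_s$ be $-1$ on $O_s$, be $\mathrm{Ad}\,r_s$ on $E(F_s)$, and be the identity on the other summands. Choose an invariant inner product. If $x\in K_t$, its $O_s$-component vanishes on $st$, hence on $F_t$. So $J_s$ preserves $K_t$. The other assertions follow from the definition.

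(2) For $x\in K_\alpha$, use Lemma 4.3(2) to extend the data equal to $x$ on $F_{t'}$ and zero on $U_{\alpha\cup t}$.

(3) The same argument works for $|\tau|=2$, and $|\tau|=1$ is trivial. For $\tau=\{t,t',t''\}$, Lemma 4.3(2) and (3) show that $K_{t''}$ maps onto the data on $tt'$. ∎

Lemma 4.3 also shows that the data on two nonadjacent faces, or on two distinct edges of one face, are linearly independent.

## 5. Nearly Gaussian laws can be glued and completed

### 5.1. Configurations and coordinates

A *block* is a translate of $I(\sigma,\tau)=W_\sigma F_\tau\subset\mathbb H^3$, where $\sigma,\tau$ are disjoint and $\sigma\cup\tau$ is a simplex. A *region* is a block or a set $CP$ with $C\subset W$ finite and convex.

A *configuration* on a region $Z$ consists of frames $y(g,v)\in Y$, for vertices $v\in P$ with $gv\in Z$, such that
$$y(gs,v)=y(g,v)r_s\qquad(v\in F_s).\tag{5.1}$$
The group $W$ acts by left translation on $g$. We consider only configurations in which $y(g,v')=y(g,v)\exp x$ with $x$ small along each edge. Write $x=\delta u'+\delta^2u''$ with $u'\in\mathfrak g'_{st}$ and $u''\in\mathfrak g''_{st}$. The collection $u$ of all $u'+u''$ is the *shape*. A configuration is determined by its shape and any one frame, which we call an *anchor*.

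Define $B(Z)$, $E(Z)$ and $\mathcal G(Z)$ as before, matching chambers by $\mathrm{Ad}\,r_s$. Lemma 4.3 provides two kinds of linear coordinates.

* **(C1)** Suppose that regions $C_iP\subset CP$ share a chamber. Attach the other chambers in order of distance, each along a set $U_\sigma$ with $\sigma$ a simplex, and choose new coordinates for each. Every $C_iP$ is then described by a common anchor and a subset of the coordinates.
* **(C2)** Let $Z=I(\sigma,\tau)$ with $\sigma\neq\emptyset$, and call $F=F_{\sigma\cup\tau}$ its *core*. Attach the cells meeting $F$ in order of dimension, each along its proper faces that meet $F$. The attaching set is a vertex, two or three consecutive edges, or $U_T$ for a triangle, diamond or star $T$. This gives *outer coordinates*, each belonging to a cell that meets $F$. A block made of such cells is described by its frames in $F$ and a subset of the outer coordinates.

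These attachments also show that minor coordinates can be prescribed freely on $Z$. Near zero, the possible values of $x$ therefore form a graph over $B(Z)\oplus E(Z)$, tangent to $B(Z)$. Consequently the manifold of shapes converges smoothly on compact sets to $\mathcal G(Z)$ as $\delta\to0$. For small $\delta$, the coordinates above are charts on any given bounded set of shapes.

### 5.2. The reference covariance

For $x=(x_g)\in\mathcal G(CP)$, put $X_g=J_gx_g$, where $g\mapsto J_g$ extends $s\mapsto J_s$. The matching condition says that $X_{gs}-X_g\in K_h:=J_gK_s$. This space depends only on the wall $h$ between $g$ and $gs$.

A *clique* is a set $\alpha$ of pairwise crossing walls. Put $K_\alpha=\bigcap_{h\in\alpha}K_h$, with orthogonal projection $\Pi_\alpha$. Fix a base point in $C$, and let $\Delta_\alpha\in K_\alpha$ be the mixed difference of $X$ on the nearest cube with walls $\alpha$. These are free coordinates on $\mathcal G(CP)$: the vector $X_g$ is the sum of the $\Delta_\alpha$ over cliques separating $g$ from the base point.

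Set $(D_0,D_1,D_2,D_3)=(\kappa^7,\kappa^3,\kappa,1)$, and define a $W$-invariant covariance by
$$\mathrm{Cov}(X_g,X_{g'})=\sum_{\alpha\text{ separating }g,g'}(-1)^{|\alpha|}D_{|\alpha|}\Pi_\alpha .$$
If $a_h$ is the indicator of the far side of $h$, then $-1_{h\text{ separates}}=2a_h(g)a_h(g')-a_h(g)-a_h(g')$. Expanding gives
$$\mathrm{Cov}(\Delta_\alpha,\Delta_\beta)=2^{|\alpha\cap\beta|}(-1)^{|\alpha\triangle\beta|}D_{|\alpha\cup\beta|}\Pi_{\alpha\cup\beta}\tag{5.2}$$
if $\alpha\cup\beta$ is a clique, and zero otherwise.

A family of covariances $\Sigma$ on $\mathcal G(Z)$ is *admissible* if its difference from this one tends to zero as $\kappa\to\infty$. After $\Delta_\alpha$ is divided by $(2^{|\alpha|}D_{|\alpha|})^{1/2}$, an admissible covariance tends to the identity. In particular it is eventually nondegenerate.

**Lemma 5.1.** *In the situation of (S2), gluing Gaussians with admissible covariances gives an admissible covariance.*

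*Proof.* Take the base point in $C_1\cap C_2$. By (W1), a wall belonging only to $C_1$ cannot cross a wall belonging only to $C_2$. So the reference covariance between the two groups of new coordinates is zero. Their glued covariance is $\Sigma_{10}\Sigma_{00}^{-1}\Sigma_{02}$, where $0$ denotes the shared coordinates. By (5.2), this is $O(\max_kD_{k+1}^2/D_k)+o(1)$, which tends to zero. ∎

### 5.3. A truncation preserved by conditional means

For a simplex $\alpha$, let $\mathcal F_\alpha$ be the finite family consisting of $K_\alpha$ and all intersections of the spaces
$$J_g(K_\alpha\cap K_{\alpha\cup t}^\perp),\qquad t\in\mathrm{lk}\,\alpha,\quad g\in W_{\mathrm{lk}\,\alpha}.$$
For $0\ne H\in\mathcal F_\alpha$, the set $\tau(H)=\{t\in\mathrm{lk}\,\alpha:H\perp K_{\alpha\cup t}\}$ is a simplex by Proposition 4.4(2). By Proposition 4.4(3), the projection $\Pi_H\Delta$ of the mixed difference on $W_\alpha$ depends only on the data on $I(\alpha,\tau(H))$. Extend it linearly to all edge data on that block.

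Fix a small $\theta>0$ and then a large $p$. Put $\theta_H=\theta^{1+\dim H}$ and $R_k=p^kD_k$. With $k=|\alpha|$, define
$$N=\frac{|\Pi_H\Delta|}{R_k\sqrt{1-\theta_H}}.$$
These seminorms and their $W$-translates are the *constraints*. The block $I(\alpha,\tau(H))$ is the *domain* of $N$, and a constraint is *in* a region if its domain is. Each edge carries a constraint that is a norm.

Call $x\in K_\alpha$ *extreme for $H$* if $|\Pi_Hx|^2\ge(1-2\theta_H)R_k^2$. Suppose that this holds, that $|x|\le R_k$, and that $x$ satisfies $N\le1$ for $H\cap H'$, where $H'\in\mathcal F_\alpha$ and $H\not\subset H'$. By Pythagoras,
$$d(x,H)\le\sqrt{2\theta_H}\,R_k,\qquad d(\Pi_Hx,H')\ge c_0\sqrt{\theta_H/\theta}\,R_k,\tag{5.3}$$
where $c_0>0$ depends only on the angles in $\mathcal F_\alpha$. For small $\theta$, it follows that the spaces for which a vector satisfying all constraints is extreme are nested. These facts persist if the constraints are exceeded by a sufficiently small amount.

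**Lemma 5.2.** *Let $Z'\subset Z$ be two blocks, or two regions made of chambers, and let $\Sigma$ be admissible on $Z$. For large $\kappa$ there is $c>0$ with the following property. If $x\in\mathcal G(Z')$ satisfies $N\le1$ for the constraints in $Z'$, then its conditional mean in $\mathcal G(Z)$ satisfies $N\le1-c$ for all other constraints in $Z$.*

*Proof.* Conditional means compose, and an admissible covariance on a block extends to a cube containing it. So it suffices to treat $I(\sigma,\tau)\subset W_\sigma P$ and the addition of one wall to a convex set.

In both cases the conditional mean is $\Sigma q$ for a functional $q=(q_\beta)$ on $\mathcal G(Z')$. Use the norm $\max_\beta p^{-|\beta|}|q_\beta|$. In row $\beta$ of (5.2), the at most seven terms indexed by proper subsets of $\beta$ have relative size $O(1/p)$. The other off-diagonal terms have relative size tending to zero as $\kappa\to\infty$. The known components of $\Delta_\beta$ have size at most $R_{|\beta|}$. Diagonal dominance gives $\|q\|\le2$ and, for every $\beta$ not containing an added wall,
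$$\Delta_\beta=2^{|\beta|}D_{|\beta|}q_\beta+O(R_{|\beta|}/p).\tag{5.4}$$
The implied constant is absolute, and the base point is arbitrary.

In the first case, $q_\beta$ lies in $H'=K_\beta\cap\bigcap_{t\in\tau}K_{\beta\cup t}^\perp$. Thus $\Delta_\beta$ is within $O(R_{|\beta|}/p)$ of its known projection to $H'$. A new constraint has $H\not\subset H'$. By (5.3), that projection is not extreme for $H$. For large $p$, the constraint is therefore strict.

In the second case, let $h$ be the new wall. Consider an old $k$-cube adjacent to $h$, with walls $\alpha$ crossing $h$, and take the base point in it. Write $\Pi=\Pi_{\alpha\cup h}$. By (5.2) and (5.4),
$$\Delta_{\alpha\cup h}=-\frac{D_{k+1}}{D_k}(\Pi\Delta_\alpha+e),\qquad e\in K_{\alpha\cup h},\quad|e|=O(R_k/p).$$
This has size $O(R_{k+1}/p)$, so the constraints on the new $(k+1)$-cube are strict.

On the new parallel $k$-cube, the mixed difference is $\Delta_\alpha+\Delta_{\alpha\cup h}$. A constraint with $H\perp K_{\alpha\cup h}$ has its domain in $Z'$, so is not new. For any other $H$, the constraint is strict if $\Delta_\alpha$ is not extreme, because $D_{k+1}/D_k\to0$. If $\Delta_\alpha$ is extreme, apply (5.3) with $H'=K_\alpha\cap K_{\alpha\cup h}^\perp$. It gives
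$$\langle\Pi_H\Delta_\alpha,\Pi\Delta_\alpha+e\rangle\ge|\Pi\Pi_H\Delta_\alpha|\big(|\Pi\Pi_H\Delta_\alpha|-\sqrt{2\theta_H}R_k-|e|\big)\ge c_1R_k^2$$
with $c_1>0$. Hence the projection to $H$ strictly decreases for large $\kappa$. ∎

### 5.4. The system

For each vertex $v\in P$, partition $Y$ into finitely many sets of positive measure and diameter at most $\eta$, permuted by the three reflections at $v$. A choice of one set for each frame is a *box*. The alphabet $\mathcal X$ is the set of boxes on $P$.

The index is $(\kappa,R,\delta,\eta)$. *Eventually* means for all large $\kappa$, then all large $R$, then all small $\delta$, then all small $\eta$. In this subsection, $o(1)$ refers to the last three limits, for each fixed large $\kappa$.

We truncate at $N\le R$ by invariant weights $\chi_I\in[0,1]$ on the boxes of each domain $I$. If $I$ is not a single cell, let $\chi_I$ indicate that the constraints with domain $I$ hold throughout the box. For a cell $c$, let $\pi_c$ be the proportion of the box on which all constraints in $c$ hold, with $\pi_c=1$ for vertices. For other cells put $\chi_c=\pi_c/\min_{c'\subsetneq c}\pi_{c'}$, or $0$ if $\pi_c=0$. Finally put $w_Z=\prod_{I\subset Z}\chi_I$.

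By the remark after (5.3), the cells carrying constraints that are borderline on a relevant box are nested. So the product telescopes to $w_P=\pi_P$. Likewise $w_Z=w_{Z'}$ whenever $w_{Z'}>0$ and the constraints not in $Z'$ are at most $R-1$.

For a covariance $\Sigma$, let $\gamma_Z$ be the measure with Haar-distributed anchor and Gaussian shape, read in a chart on $|u|\le R^2$. We use the same symbol for its image on boxes. Changing the chart or anchor changes it by a factor $1+o(1)$. A law on the boxes of $Z$ is **admissible** if it equals
$$(1+o(1))\,w_Z\gamma_Z$$
uniformly, for an admissible covariance. Lemma 5.2 leaves a margin $cR\to\infty$, which gives:

(‡) Uniformly over boxes on $Z'$ with $w_{Z'}>0$, the conditional $\gamma_Z$-probability that $w_Z\neq w_{Z'}$ is $o(1)$.

**Proposition 5.3.** *Admissible laws form a system. Marginals of admissible laws on blocks are admissible. Completion also holds for a cover of a block by blocks as in (C2), one of which contains the core.*

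*Proof.* The assertions on marginals follow from (‡). In (S2), each domain lies in one of the two regions, so the weights multiply correctly. Lemma 5.1 then applies.

For completion, let $m_i$ be the given laws on $Z_i\subset Z$. Their covariances agree on intersections. Extend their differences from the reference covariance by a fixed linear rule. In case (C1), set unspecified entries to zero. In case (C2), do the same for entries between outer coordinates. The blocks containing a given outer coordinate meet the core in cells through a common vertex. Lemma 4.3(3) gives core coordinates adapted to those cells, so the remaining entries extend too. After averaging, we have an invariant admissible covariance on $Z$.

Start with $w_Z\gamma_Z$. The errors $h_i$ in its marginals are consistent and satisfy $|h_i|\le\varepsilon w_{Z_i}\gamma_{Z_i}$ with $\varepsilon=o(1)$. Put $f_i=h_i/w_{Z_i}$, with $f_i=0$ where the weight vanishes. By (‡), the $f_i$ are consistent up to $o(1)\varepsilon\gamma$. Regard them as densities constant on boxes. They are supported where $|u|=O(R)$.

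We claim that there is $f$ with $|f|\le C\varepsilon\gamma_Z$ whose marginals are within $o(1)\varepsilon\gamma_{Z_i}$ of the $f_i$. Here $C$ is independent of $R,\delta,\eta$.

In case (C1), condition on the common anchor and use Lemma 2.2.

In case (C2), consider the sets $O$ of outer coordinates contained in some $Z_i$, in order of size. For each, construct a density in the core frames and $O$, consistent up to the allowed error with all earlier densities and all $f_i$. For $O=\emptyset$ use the block containing the core. For $O\ne\emptyset$, only blocks containing $O$ impose new conditions, and these share a vertex of the core. Use it as the anchor, choose core coordinates adapted to the cells through it, and apply Lemma 2.2. One more application joins these densities, since all include the core. Supports stay within $|u|=O(R)$, so all charts remain valid. This proves the claim.

Push $f$ forward to boxes. By (‡), the marginals of $w_Zf$ are $h_i+o(1)\varepsilon w_{Z_i}\gamma_{Z_i}$. Adding $w_Zf$ thus reduces the errors by a uniform factor $o(1)$, and they remain consistent. Iteration gives exact marginals, with total correction $o(1)w_Z\gamma_Z$. The result is nonnegative and admissible. Average it over the finite group. ∎

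### 5.5. A chamber law with symmetric faces

The faces of $P$ have no common anchor, so the first law needs a separate argument.

**Proposition 5.4.** *There is an admissible law on $P$ whose marginal on each $F_s$ is $s$-invariant.*

*Proof.* Fix $\kappa$ and a large $R$. Let $\mu_\delta$ be the reference Gaussian on shapes of $P$, conditioned on all constraints $N\le R$. Thus $\mu_0$ lives on a convex subset of $\mathcal G$, and it is invariant under every $J_s$. By Lemma 5.2, the marginal densities on faces and edges are bounded above and below on their supports. They converge uniformly there as $\delta\to0$.

Consider families $\phi=(\phi_s)$ of $L^1$ functions of the face shapes. Call $\phi$ *odd* if $\phi_s\circ\mathrm{Ad}\,r_s=-\phi_s$ for all $s$, and a *relation* if $\sum_s\phi_s=0$. An *edge relation* has the form $\phi_s=\sum_t\psi_{st}$, where $\psi_{st}=-\psi_{ts}$ is a function of the shape on $st$. It is *trivial* if each $\psi_{st}$ is odd under both $r_s$ and $r_t$. We shall prove, uniformly for small $\delta$ and odd $\phi$, that
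$$\inf_{\psi\text{ trivial}}\|\phi-\psi\|_1\le C\Big\|\sum_s\phi_s\Big\|_{L^1(\mu_\delta)}.\tag{5.5}$$

**Step 1: compactness.** Let $\delta_i\to0$, with $\delta_i=0$ allowed, and let $\phi^i$ be bounded with $\sum_s\phi^i_s\to0$. Compare functions for different $\delta$ in charts, extending them by zero. Write $\equiv$ for equality up to an $L^1$-precompact sequence. Let $\mathsf E_s$ and $\mathsf E_{st}$ be the conditional expectations on face and edge shapes.

The operators $\mathsf E_s\mathsf E_u$, for distinct nonadjacent $s,u$, take bounded sequences to precompact ones. So do $\mathsf E_t\mathsf E_s\mathsf E_u$, for distinct neighbors $t,u$ of $s$. Indeed, by the independence noted after Proposition 4.4, their transition laws are images under submersions of smooth densities cut off by constraints. Smoothing the cutoffs approximates these laws uniformly in $L^1$ by equi-Lipschitz densities.

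For adjacent $s,t$, we have $(\mathsf E_s\mathsf E_t)^k\to\mathsf E_{st}$ in operator norm, uniformly in $\delta$. To see this, fix the edge shape and resample the two faces alternately. By Lemma 5.2, each transition has density bounded below on a fixed ball about the Gaussian conditional mean. These means are alternating orthogonal projections, so they converge uniformly to the conditional mean given the edge. Hence some power satisfies Doeblin's minorization condition. This gives convergence on $L^\infty$, and on $L^1$ by duality.

Now $\phi_s\equiv-\sum_{t\in\mathrm{lk}\,s}\mathsf E_s\phi_t$. Hence $\mathsf E_t\phi_s\equiv-\mathsf E_t\mathsf E_s\phi_t$, and the same holds with $s,t$ exchanged. It follows that $\mathsf E_s\phi_t\equiv(\mathsf E_s\mathsf E_t)^k\mathsf E_s\phi_t$ for all $k$, so $\mathsf E_s\phi_t\equiv\mathsf E_{st}\phi_t$. Put $\psi_{st}=\frac12\mathsf E_{st}(\phi_s-\phi_t)$. Then
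$$\phi_s\equiv\sum_t\psi_{st},\qquad \psi_{st}\equiv\mathsf E_{st}\phi_s\equiv-\mathsf E_{st}\phi_t.\tag{5.6}$$
If the $\phi^i$ are odd, the second pair of identities lets us replace $\psi_{st}$ by its doubly odd part. Thus a subsequence converges after trivial relations are subtracted.

**Step 2: reduction to polynomials at $\delta=0$.** By (5.6), the map $\phi\mapsto\psi$ on the space of relations is a compact perturbation of the identity. So edge relations form a closed subspace of finite codimension.

The dilations $\phi(x)\mapsto\phi(zx)$, for $0<z\le1$, act as a continuous semigroup on the finite-dimensional quotient. Their inverses have norm $O(z^{-d})$ for some $d$. Smooth relations are dense, by dilation and convolution. The Taylor polynomial of a smooth relation is a relation. If its degree exceeds $d$, the remainder has class zero, by the bound on the inverses. Thus every relation is an edge relation plus a polynomial relation.

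Suppose that the relation is odd. Then for each $s$, the $r_s$-even parts of the $\psi_{st}$ sum to a polynomial. Fix $t$. For each other neighbor $u$ of $s$, differentiate in a direction that fixes the edge $su$ and is arbitrary on $st$. This shows that the even part of $\psi_{st}$ is itself a polynomial, as in the Darmois–Skitovich theorem. Hence every odd relation is a trivial relation plus an odd polynomial relation.

**Step 3: odd polynomial relations are trivial.** Filter polynomials by their order of vanishing along the even cocycles. The terms of lowest order form a relation on $A\oplus\bigoplus_uO_u\oplus E(P)$. In this graded model, a face sees the restriction of $A$ and only the non-even parts of the other summands. All the sign changes $J_t$ therefore act on the data of each $F_s$, and they act trivially unless $t$ is in the star of $s$.

Decompose the relation into characters, indexed by the set $T$ of generators acting by $-1$. The term for $F_s$ vanishes unless $s\in T$ and $T$ lies in the star of $s$. So for fixed $T$, the faces involved form a simplex.

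Compatible data on these faces extend to $P$. For $A$ this is Lemma 4.3(2), and for $O_u$ it holds because two unrestricted edges solve its equation. Two adjacent edges of a face are independent in each summand, so there are coordinates adapted to these faces and their common edges. Comparing monomials shows that the relation is an edge relation. It is doubly odd because of its character.

Subtract the corresponding trivial relation. This raises the order of vanishing without raising the degree, so the process ends.

Steps 2 and 3 show that every odd relation at $\delta=0$ is trivial. If (5.5) failed, Step 1 would give a sequence at distance one from the trivial relations converging to such a relation. This proves (5.5).

**Step 4: conclusion.** The face marginals are symmetric up to a factor tending to $1$. By (5.5), integration against $\mu_\delta$ has norm tending to zero on the subspace $\{\sum\phi_s:\phi\text{ odd}\}$ of $L^1(\mu_\delta)$. By Hahn–Banach, it is represented there by some $f$ with $\|f\|_\infty\to0$. The measure $(1-f)\mu_\delta$ is positive and has exactly symmetric face marginals.

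Normalize it, add a Haar-distributed anchor, and pass to boxes. Haar measure is right invariant, so the choice of anchor is immaterial and the symmetry is retained. Since $w_P=\pi_P$, the law is admissible. ∎

**Corollary 5.5.** *The system has a cube family.*

*Proof.* We construct $W_{\sigma\cup\tau}$-invariant admissible laws on $I(\sigma,\tau)$, by increasing $|\sigma|$ and then decreasing $|\tau|$. Proposition 5.4 treats $\sigma=\emptyset$. Otherwise, use Proposition 5.3 to complete the laws on
$$gI(\sigma\setminus s,\tau)\quad(s\in\sigma,\ g\in W_\sigma),\qquad I(\sigma,\tau\cup t)\quad(t\in\mathrm{lk}(\sigma\cup\tau)).$$
Two opposite blocks of the first kind meet in $I(\sigma\setminus s,\tau\cup s)$, whose law is $s$-invariant. Every other nonempty intersection is an earlier block to which both laws restrict. So the data are consistent. Take $\nu_\sigma$ to be the law on $I(\sigma,\emptyset)$. ∎

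## 6. From periodic configurations to the geometry and topology of the ambient manifold

### 6.1. The proof of Theorem 1.4

Apply Theorem 3.2 to Corollary 5.5, and fix an index with $\delta$ and $\eta$ sufficiently small. Every labelling in the support of the resulting law is fixed by a finite-index subgroup $W_0<W$. We take $W_0$ torsion-free and orientation-preserving.

Choose a point in each partition set at a fixed vertex of $P$. By (5.1) and the constraints, a labelling gives a $W_0$-invariant map $y:W\to Y$ with
$$y(gs)=y(g)c(g,s),$$
where $c(g,s)$ is uniformly as close to $r_s$ as we wish. Since anchors are Haar distributed, we can also place $y(1)$ as close as we wish to any given $y_0\in Y$.

The product of the $c(g,s)$ around a defining relator is close to the identity and fixes a point of $Y$. It is therefore the identity. So $y$ lifts to $\tilde y:W\to G$, with $\tilde y(hg)=\varphi(h)\tilde y(g)$ for a homomorphism $\varphi:W_0\to\Gamma$.

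Let $W$ act on $\mathbb H^3\subset\mathbb H^n$ by the original reflections. Choose a smooth compactly supported $\zeta\geq0$ with $\sum_g\zeta(g^{-1}x)=1$. Define $f(x)$ to be the normalization to the hyperboloid of
$$\sum_{g\in W}\zeta(g^{-1}x)\,\tilde y(g)g^{-1}x.$$
This map is $\varphi$-equivariant. If the $e_s$ are close to the $e_s^0$ and the $c(g,s)$ are close to the $r_s$, then on every chamber $f$ is uniformly $C^2$-close to a totally geodesic isometric embedding. It descends to an $\epsilon$-geodesic immersion $W_0\backslash\mathbb H^3\to M$.

The limit set of $\rho(W)$ lies in no round $2$-sphere. Otherwise $\rho(W)$ would preserve a $4$-dimensional subspace near $\mathbb R^{3,1}$. This subspace would contain every $e_s$, contrary to Proposition 4.2. As $c(g,s)\to r_s$, the maps $\tilde y(1)^{-1}f$ are uniform quasi-isometric embeddings converging on compact sets to a $\rho$-equivariant one. Their limit sets converge, so they too eventually lie in no round $2$-sphere. Hence the immersion is not homotopic to a totally geodesic one. ∎

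### 6.2. The proof of Theorem 1.1

Let $n=4$. By Moore's ergodicity theorem, choose $y_0$ with dense orbit under $\mathrm{SO}_0(3,1)$. Given $\epsilon_1>0$, some compact ball in the corresponding hyperplane has $\epsilon_1$-dense tangent spaces in the Grassmann bundle of $M$. In Section 6.1 we can make $f$ as $C^1$-close to this hyperplane on the ball as we wish. We can also make it $\min(\epsilon,\epsilon_1)$-geodesic.

Let $\xi_-\neq\xi_+$ be points of $\partial\mathbb H^4$. Some lift of the hypersurface has a tangent space within $2\epsilon_1$ of one orthogonal to the geodesic $\xi_-\xi_+$. Its intrinsic geodesic rays from that point have curvature less than $\epsilon_1$. Their endpoints are therefore visually close to those of the ambient rays with the same initial directions. The limit set is thus an embedded sphere, uniformly close as a parametrized sphere to the equator between $\xi_-$ and $\xi_+$. For small $\epsilon_1$, it separates them. ∎

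### 6.3. Cubulations and random walks

*Proof of Corollary 1.2.* By [BW, Theorem 1.4], a hyperbolic group acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex if any two boundary points lie in $H$-distinct components of the complement of the limit set of some quasiconvex codimension-one subgroup $H$. The conjugates of the side-preserving subgroup of $\varphi(W_0)$ satisfy this condition.

By [Ag, Theorem 1.1 and Corollary 1.2], a nonelementary cubulated hyperbolic group is virtually special and large, and has separable quasiconvex subgroups. It is linear over $\mathbb Z$ by [HW]. This gives (1), and largeness gives (2). The hypersurface embeds in $\varphi(W_0)\backslash\mathbb H^4$, so by separability it embeds in a finite cover of $M$. ∎

*Proof of Corollary 1.3.* By [Bog, Theorem 1.1], the conclusion holds for any cocompact real hyperbolic lattice containing a convex cocompact codimension-one subgroup. Apply Theorem 1.1 to a torsion-free subgroup of finite index. ∎
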